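\documentclass[letterpaper]{amsart}
\usepackage{amsmath, amsthm, amssymb, hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\DeclareMathOperator{\supp}{supp}

\title{Large Genus Asymptotics for the Number of Simple Closed Geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a prime geodesic theorem for simple closed geodesics that is uniform in the genus $g$. It gives their number in closed form, with relative error tending to zero, for all lengths between $g^{\varepsilon}$ and $g^{1-\varepsilon}$. It holds on every hyperbolic surface with a mild spectral gap and without an excess of short geodesics, and in particular on Weil--Petersson random surfaces and on principal congruence surfaces. Asymptotics of this kind were previously available only below the length $g^{1/2}$, where almost all closed geodesics are simple. The proof expresses the count through the virial series of a gas of non-crossing lines in the hyperbolic plane, and then sums this series exactly.
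\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the number of simple closed geodesics on an individual hyperbolic surface, when the length and the genus grow together. Sections \ref{Counting} and \ref{LargeGenus} give the background, and Section \ref{Results} contains the statements.

\subsection{Counting Simple Closed Geodesics}
\label{Counting}

Let $X$ be a closed, connected, oriented hyperbolic surface of genus $g$. Unless stated otherwise, closed geodesics are primitive and unoriented. By the prime geodesic theorem of Huber \cite{Hub}, the number of closed geodesics on $X$ of length at most $L$ is asymptotic to $e^L/2L$. Let $N_X(L)$ denote the number of those that are simple. Mirzakhani \cite{Mir1} proved that
\begin{equation}
\label{mirzakhani}
N_X(L) = \big(c(X) + o(1)\big) L^{6g-6}, \qquad \text{as $L$ tends to $\infty$},
\end{equation}
for some $c(X) > 0$, and Eskin--Mirzakhani--Mohammadi \cite{EMM} obtained a power saving in the error. In both results the surface is fixed first, and neither says how large $L$ must be in terms of $g$.

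\subsection{Large Genus Limits}
\label{LargeGenus}

The Weil--Petersson average of $c(X)$ is a sum of intersection numbers of $\psi$-classes. Aggarwal \cite{Agg} found the large genus asymptotics of such numbers and of the associated Masur--Veech volumes. Delecroix--Goujard--Zograf--Zorich \cite{DGZZ} used these to describe a random multicurve in large genus. In that line of work $L$ tends to $\infty$ before $g$ does.

In the opposite order of limits, Mirzakhani--Petri \cite{MP} showed that the lengths of the geodesics of bounded length on a random surface form a Poisson process. Lipnowski--Wright \cite{LW} conjectured, and Wu--Xue \cite{WX} proved, that on a random surface most geodesics much shorter than $g^{1/2}$ are simple and most geodesics much longer than $g^{1/2}$ are not. Dozier--Sapir \cite{DS} proved the second assertion, up to a logarithm, for all surfaces with spectral gap and systole bounded below.

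Below $g^{1/2}$, the simple geodesics can therefore be counted by counting all geodesics. Above $g^{1/2}$ they form a very small minority, and the results just quoted bound their number from above without determining it. Mirzakhani's integration formula expresses the mean of $N_X(L)$ through Weil--Petersson volumes, but it does not show that any particular surface is close to the mean. Our aim is to determine $N_X(L)$ itself.

\subsection{Results}
\label{Results}

Throughout, we set $\chi = 2g-2$. The following two definitions give the growth rate and the class of surfaces that we consider.

\begin{definition}
\label{psi}
The function $\beta^{-1} - \pi \cot(\pi\beta) = \sum_{k \ge 1} 2\beta/(k^2 - \beta^2)$ increases from $0$ to $\infty$ on $(0,1)$. For $L > 0$, set $\rho = L/(\pi^2\chi)$, and define $\beta = \beta(\rho) \in (0,1)$ and $\Psi_g(L)$ by
\begin{equation*}
\frac{1}{\beta} - \pi\cot(\pi\beta) = \frac{1}{\rho}; \qquad \Psi_g(L) = \beta L + \chi \log\left(\frac{\pi}{\sin(\pi\beta) - \pi\beta\cos(\pi\beta)}\right).
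\end{equation*}
\end{definition}

The first equation says that the second expression is stationary in $\beta$. Hence
\begin{equation}
\label{psiderivative}
\Psi_g'(L) = \beta, \qquad \lim_{L \rightarrow 0} \Psi_g(L) = 0.
\end{equation}

\begin{definition}
\label{regular}
For $\eta > 0$, we call $X$ \emph{$\eta$-regular} if the following three conditions hold.
\begin{enumerate}
\item The first positive Laplace eigenvalue satisfies $\lambda_1(X) \ge g^{-\eta}$.
\item The systole of $X$ is at least $g^{-1}$.
\item For each $R > 0$, there are at most $g^{\eta}e^R$ closed geodesics on $X$ of length at most $R$.
\end{enumerate}
\end{definition}

Our main result is proved in Section \ref{ProofMain}.

\begin{thm}
\label{main}
Fix $\varepsilon \in (0, \frac12)$, and let $g$ be sufficiently large in terms of $\varepsilon$. For every $\frac{\varepsilon}{20}$-regular surface $X$ of genus $g$ and every $L \in [g^{\varepsilon}, g^{1-\varepsilon}]$,
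\begin{equation}
\label{count}
N_X(L) = \frac{e^{\Psi_g(L)}}{2L}\big(1 + O(g^{-\varepsilon/2})\big).
\end{equation}
More generally, for every $\Delta \in [g^{-1}, L]$, the difference $N_X(L) - N_X(L - \Delta)$ equals $1 - e^{-\Delta}$ times the right side of \eqref{count}. The implicit constants depend only on $\varepsilon$.
\end{thm}

Expanding in $L/\chi$ gives
\begin{equation*}
\Psi_g(L) = L - \frac{L^2}{2\pi^2\chi} - \frac{L^3}{3\pi^4\chi^2} + \frac{(\pi^2-6)L^4}{12\pi^6\chi^3} + \cdots.
\end{equation*}
The threshold $g^{1/2}$ is thus the first in an infinite sequence. A new term enters \eqref{count} at each of the lengths $g^{1/2}, g^{2/3}, g^{3/4}, \ldots$, and none of these terms depends on the surface.

The next two corollaries are proved in Section \ref{ProofCorollaries}.

\begin{cor}
\label{random}
Fix $\varepsilon \in (0,\frac12)$, and sample $X$ from the Weil--Petersson probability measure on $\mathcal{M}_g$. With probability tending to $1$ as $g$ tends to $\infty$, the asymptotic \eqref{count} holds simultaneously for all $L \in [g^{\varepsilon}, g^{1-\varepsilon}]$.
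\end{cor}

For an explicit family, fix integers $a, b > 0$ such that the rational quaternion algebra with $\mathbf{i}^2 = a$ and $\mathbf{j}^2 = b$ is a division algebra. The elements of norm one in $\mathbb{Z}[\mathbf{i}, \mathbf{j}]$ give a cocompact Fuchsian group $\Gamma(1)$. For a large prime $p$, let $\Gamma(p)$ be the subgroup of those congruent to $\pm 1$ modulo $p$, and let $X(p) = \Gamma(p) \backslash \mathbb{H}$.

\begin{cor}
\label{arithmetic}
Fix $\varepsilon \in (0,\frac12)$. For all sufficiently large primes $p$, the asymptotic \eqref{count} holds on $X(p)$ for all $L \in [g^{\varepsilon}, g^{1-\varepsilon}]$, where $g$ is the genus of $X(p)$.
\end{cor}

\begin{rem}
We prove nothing about individual surfaces when $L$ is of order $g$ or larger, so the passage from \eqref{count} to \eqref{mirzakhani} remains incomplete. On average, however, $\Psi_g$ also describes the far end. The mean number of nonseparating simple geodesics of length at most $L$ is $(2V_g)^{-1}\int_0^L \ell V_{g-1,2}(\ell,\ell) d\ell$, where $V$ denotes Weil--Petersson volume. Insert the asymptotics of \cite{Agg} for the two-point intersection numbers in the top coefficient, and $V_g \sim (2g-3)!(4\pi^2)^{2g-3}(\pi g)^{-1/2}$ from \cite{MZ,WLQ,LX}. Stirling's formula then shows that the ratio of this mean to $e^{\Psi_g(L)}/(2\beta L)$ tends to $\pi/\sqrt{3}$, if first $L$ and then $g$ tends to $\infty$. We will not use this remark.
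\end{rem}

The proof has two parts. First, we describe a random closed geodesic by a chain of short segments in which non-adjacent segments are exactly independent. Counting closed orbits through mixing goes back to Margulis \cite{Mar}, and was carried out in large genus in \cite{DS}. We evaluate the probability that the chain does not cross itself in terms of integrals over configurations of lines in the hyperbolic plane, indexed by $2$-connected graphs. These are the coefficients of Mayer's virial series; see \cite{PT} for their appearance in a gas with a fixed number of particles.

Second, we sum this series. A line separates the plane, so the gas of non-crossing lines has a Markov property. Together with M\"obius invariance, this forces a power law, much as in the work of Curien--Werner \cite{CW} on ideal triangulations. The equation for $\beta$ in Definition \ref{psi} has already appeared as the saddle point equation for Weil--Petersson volumes with a long boundary \cite{SSS,WLQ}. That is what suggested the closed form, although our derivation does not use volumes.

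Section \ref{Preliminaries} collects preliminary facts. Section \ref{Asymptotics} reduces the results above to Propositions \ref{avoid} and \ref{closedform}, which are proved in Sections \ref{Avoiding} and \ref{Summation}, respectively.

\section{Miscellaneous Preliminaries}
\label{Preliminaries}

\subsection{Configurations of Lines}

A \emph{line} is an unoriented complete geodesic in the hyperbolic plane $\mathbb{H}$. Let $\mu$ be the invariant measure on lines that equals $(b-a)^{-2} da\, db$ in terms of the endpoints $a < b$ in the half-plane model. A line crossing a fixed line is determined by the position $s$ and the angle $\theta \in (0,\pi)$ of the crossing. In these coordinates, Crofton's formula reads
\begin{equation}
\label{crofton}
d\mu = \tfrac12 \sin\theta \, d\theta \, ds.
\end{equation}

A simple graph with at least two vertices is \emph{irreducible} if it is connected and remains so after the deletion of any one vertex. A single edge is irreducible. We write $|H|$ for the number of edges of a graph $H$. A family of lines indexed by the vertices of $H$ \emph{realizes} $H$ if the two lines of each edge cross. The points where they do so are the \emph{crossings} of the family.

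\begin{definition}
Let $H$ be an irreducible graph on $\{1, \ldots, r\}$, and fix a line $x_1$. Let $b(H)$ be the measure, modulo translations along $x_1$, of the families $(x_1, \ldots, x_r)$ realizing $H$. Explicitly, choose any neighbor $k$ of $1$. Then $b(H)$ is the $\mu^{r-1}$-measure of those families for which $x_1 \cap x_k$ lies in a given unit segment. Set $b_r = \sum_H (-1)^{|H|} b(H)$, where the sum is over all such graphs.
\end{definition}

\begin{lem}
\label{tail}
Each $b(H)$ is finite. The families whose set of crossings has diameter at least $R$ contribute at most $C_r e^{-R/2}$ to it.
\end{lem}

\begin{proof}
Take a spanning tree of $H$ rooted at $1$. Describe each line by the position and angle at which it crosses its parent, measuring positions on a line from the crossing with its own parent. By \eqref{crofton}, families of diameter at most $R+1$ contribute at most $C_r(R+1)^r$.

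Suppose now that the diameter lies in $[R, R+1]$, with $R \ge 1$, and is attained by the crossings of two edges $e$ and $e'$. These edges lie on a common cycle of $H$. Choose the tree to contain all of this cycle except $e'$. Varying the angle at $e$ rotates one of the two lines of $e'$ about the crossing $o$ of $e$, and it fixes the other. The part of any line at distance at least $R$ from $o$ is seen from $o$ within two arcs of size $O(e^{-R})$. So the angle at $e$ is confined to a set of measure $O(e^{-R})$, and these families contribute at most $C_r(R+1)^re^{-R}$. Summing over $R$ finishes the proof.
\end{proof}

\subsection{The Geodesic Flow}

Let $G = \mathrm{PSL}_2(\mathbb{R})$, identified with the unit tangent bundle of $\mathbb{H}$. Write $X = \Gamma\backslash\mathbb{H}$ and $Y = \Gamma\backslash G$. The geodesic flow is right multiplication by $a_t = \mathrm{diag}(e^{t/2}, e^{-t/2})$. Fix a Haar measure on $G$, let $V$ be the volume of $Y$, and let $dv$ denote the invariant probability measure on $Y$. A unit vector consists of a line, one of its two orientations, and a position $t$ on it. In these coordinates,
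\begin{equation}
\label{haar}
V^{-1} \, \mathrm{Haar} = (2\pi^2\chi)^{-1} d\mu \, dt.
\end{equation}
Indeed, $\int \mathrm{length}(x \cap D)\, d\mu(x) = \frac{\pi}{2}\mathrm{Area}(D)$ for any region $D$, and $X$ has area $2\pi\chi$.

We need a mixing estimate whose constants do not depend on $X$.

\begin{lem}[{\cite{CHH}}]
\label{mixing}
Let $0 < \lambda \le \min\{\lambda_1(X), \frac14\}$. For smooth real functions $f_1, f_2$ on $Y$ and $t \ge 0$,
\begin{equation*}
\left| \int_Y f_1(v) f_2(va_t)\, dv - \int_Y f_1 \int_Y f_2 \right| \le C e^{-\lambda t/4} \|f_1\|_{C^1}\|f_2\|_{C^1},
\end{equation*}
where $C$ is an absolute constant.
\end{lem}

To obtain this form, let $k = \lceil \lambda^{-1} \rceil$. The $\mathrm{SO}(2)$-finite matrix coefficients of each nontrivial irreducible constituent of $L^2(Y)$ lie in $L^{2k}(G)$. By \cite{CHH}, the coefficients between unit $\mathrm{SO}(2)$-eigenvectors of mean zero are then at most $\Xi(a_t)^{1/k}$, where $\Xi(a_t) = O(e^{-t/3})$ is the Harish-Chandra function. One derivative suffices to sum over the $\mathrm{SO}(2)$-types.

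\subsection{Polymer Partition Functions}

Equip $\mathbb{Z}/n\mathbb{Z}$ with its cyclic distance. Given real weights $z(S)$ on its nonempty subsets, let $\mathcal{Z}(z)$ be the sum of $\prod_j z(S_j)$ over all unordered families $\{S_j\}$ of subsets at mutual distance at least $2$. The empty family contributes $1$. The following lemma is proved by Dobrushin's induction \cite{Dob}.

\begin{lem}
\label{polymer}
Suppose that $\sum_{S \ni i} |z(S)| 8^{|S|} \le \frac12$ for each $i$, and that the same holds for $z'$. Then $\mathcal{Z}(z)$ and $\mathcal{Z}(z')$ are positive, and
\begin{equation*}
\big|\log \mathcal{Z}(z) - \log\mathcal{Z}(z')\big| \le \sum_S 8^{|S|}\big|z(S) - z'(S)\big|.
\end{equation*}
\end{lem}

\begin{proof}
Let $\mathcal{Z}_I$ be the sum restricted to subsets of $I$. Let $S^+$ be the set of indices within distance $1$ of $S$, so that $|S^+| \le 3|S|$. For $i \in I$,
\begin{equation*}
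\mathcal{Z}_I = \mathcal{Z}_{I\setminus\{i\}} + \sum_{i \in S \subseteq I} z(S)\mathcal{Z}_{I \setminus S^+}.
\end{equation*}
We claim that $\mathcal{Z}_I \ge \frac12 \mathcal{Z}_{I\setminus\{i\}} > 0$. By induction on $|I|$ we have $0 < \mathcal{Z}_{I\setminus S^+} \le 8^{|S|}\mathcal{Z}_{I\setminus\{i\}}$, and so the claim follows from the hypothesis. Consequently $0 < \partial \log\mathcal{Z}/\partial z(S) \le 8^{|S|}$. The hypothesis is convex in $z$, so we may integrate this bound along the segment from $z$ to $z'$.
\end{proof}

\section{Asymptotics for $N_X(L)$}
\label{Asymptotics}

In this section and the next, we fix $\varepsilon \in (0,\frac12)$, a length $L_0 \in [g^{\varepsilon}, g^{1-\varepsilon}]$, and an $\eta$-regular surface $X$, where $\eta = \varepsilon/20$. Constants may depend on $\varepsilon$, and $g$ is large. For $L \in [L_0/4, 2L_0]$, we set
\begin{equation*}
n = \lceil L_0 g^{-2\eta}\rceil; \quad m = \frac{L}{n}; \quad \delta = e^{-(\log g)^2}; \quad q = g^{8\eta - 1}; \quad \kappa = g^{-\varepsilon/2}; \quad K = \left\lceil \frac{80}{\varepsilon} \right\rceil.
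\end{equation*}
Then $n$ tends to $\infty$ with $g$, the length $m$ is of order $g^{2\eta}$, and $nq \le \kappa$.

\subsection{Closed Chains}
\label{Chains}

Let $\varphi$ be a smooth probability density on $G$, supported in the $\delta$-ball about the identity, with $\varphi(u^{-1}) = \varphi(u)$ and $\|\varphi\|_{C^1} = O(\delta^{-4})$. Let $F$ be the density of $u a_m u'$, where $u$ and $u'$ are independent with density $\varphi$. For $v, w \in Y$, set
\begin{equation*}
k(v,w) = V\sum_{h \in G:\, vh = w} F(h); \qquad \varphi_v(w) = V\sum_{u \in G:\, vu = w}\varphi(u).
\end{equation*}
Then $k(v,w) = \int_Y \varphi_v(y)\varphi_w(ya_m)\,dy$. Since $\delta$ is much smaller than the systole, $\|\varphi_v\|_{C^1} = O(g\delta^{-4})$. Lemma \ref{mixing} with $\lambda = g^{-\eta}$ gives
\begin{equation}
\label{kernel}
\big|k(v,w) - 1\big| \le Cg^2\delta^{-8}e^{-\lambda m/4} \le \delta.
\end{equation}

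\begin{definition}
A \emph{closed chain} is a family $(v_i, h_i) \in Y \times G$, indexed by $i \in \mathbb{Z}/n\mathbb{Z}$, such that $v_ih_i = v_{i+1}$ and $F(h_i) > 0$. The pair $(v_i,h_i)$ is its $i$-th \emph{block}. Let $\sigma_i$ be the geodesic segment in $X$ obtained by joining the base points of $\widetilde{v}_i$ and $\widetilde{v}_ih_i$, for a lift $\widetilde{v}_i \in G$ of $v_i$. Define two measures on closed chains by integrating over the $v_i$ and summing over the $h_i$, with weights
\begin{equation*}
\mathbb{M} = \prod_i VF(h_i)\,dv_i; \qquad \mathbb{P} = \prod_i \frac{VF(h_i)}{k(v_i,v_{i+1})}\,dv_i.
\end{equation*}
\end{definition}

By \eqref{kernel}, the density of $\mathbb{M}$ with respect to $\mathbb{P}$ is $1 + O(n\delta)$ everywhere. Under the probability measure $\mathbb{P}$, the $v_i$ are independent and uniform, and each $h_i$ is then chosen independently with a law depending on $(v_i,v_{i+1})$. Hence \emph{sets of blocks at mutual distance at least $2$ are independent}.

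The segments $\sigma_i$ have length $m + O(\delta)$ and form a closed path with bends of angle $O(\delta)$. This path is therefore homotopic to a closed geodesic $\gamma$, possibly not primitive, of length $L + O(n\delta)$. Moreover, $\gamma$ splits into $n$ arcs, the $i$-th of which follows $\sigma_i$ within distance $O(\delta)$.

Let $\omega_L$ be the probability density of the translation length of a product of $n$ independent elements of $G$ with density $F$.

\begin{lem}
\label{weight}
The closed chains that give a prescribed primitive unoriented geodesic of length $\ell$ have $\mathbb{M}$-measure $\ell\,\omega_L(\ell)/\big(2\sinh^2(\ell/2)\big)$. The function $\omega_L(\ell)$ vanishes unless $\ell = L + O(n\delta)$, and for every $\ell \in [L_0/3, 3L_0/2]$,
\begin{equation}
\label{partition}
\int \omega_L(\ell)\, dL = 1 + O(\delta).
\end{equation}
\end{lem}

\begin{proof}
Let $A = \{a_t\}$. Unfolding as in the Selberg trace formula, the chains giving a primitive conjugacy class of length $\ell$ have measure $\ell \int_{A\backslash G}F^{*n}(y^{-1}a_{\ell}y)\,dy$. By the Weyl integration formula, this orbital integral equals $\omega_L(\ell)/(4\sinh^2(\ell/2))$. An unoriented geodesic corresponds to two conjugacy classes, which gives the first statement. This description also shows that $\omega_L(\ell)$ is continuous in $(L,\ell)$.

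Now fix the $u_i$ and $u_i'$, and let $\ell(L)$ be the translation length of $\prod_i u_ia_{L/n}u_i'$. As noted above, $\ell(L) = L + O(n\delta)$. Composing a hyperbolic element with a translation by $dt$ along a line near its axis changes its length by $\cos\theta\,dt$ or $\cosh d\,dt$, where $\theta$ is the angle or $d$ the distance between the two lines. Each of the $n$ factors $a_{L/n}$ translates along a line for which this angle or distance is $O(\delta)$. Thus $\ell'(L) = 1 + O(\delta)$. A change of variables gives \eqref{partition} for almost every $\ell$, and continuity gives it for all $\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\label{ProofMain}

Whether $\gamma$ is simple depends on all the blocks. We bound this event on both sides using events that each depend on two blocks.

\begin{definition}
Let $e = \{i,j\}$ be a pair of distinct indices.
\begin{enumerate}
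\item Suppose $i$ and $j$ are not adjacent. Let $A_e^+$ be the event that $\sigma_i$ and $\sigma_j$ come within distance $\delta^{1/2}$. Let $A_e^-$ be the event that they cross with acute angle at least $\delta^{1/3}$, at a point at least $\delta^{1/3}$ away from the ends of each segment.
\item Suppose $j = i+1$. Let $A_e^+$ be the event that a lift to $\mathbb{H}$ of the path $\sigma_i\sigma_{i+1}$ comes within $\delta^{1/2}$ of a nontrivial $\Gamma$-translate of itself. Let $A_e^-$ be empty.
\end{enumerate}
\end{definition}

If no $A_e^+$ occurs, then $\gamma$ is primitive and simple. If $\gamma$ is simple, then no $A_e^-$ occurs. Theorem \ref{main} now rests on the following two propositions, in which $\rho = L/(\pi^2\chi)$ as before.

\begin{prop}
\label{avoid}
Let $(A_e)$ be either of the families $(A_e^+)$ and $(A_e^-)$. Then
\begin{equation*}
\log \mathbb{P}[\text{\emph{no $A_e$ occurs}}] = L\sum_{r=2}^K \frac{b_r\rho^{r-1}}{r!} + O(\kappa).
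\end{equation*}
\end{prop}

\begin{prop}
\label{closedform}
The function $1 - \beta(\rho)$ extends analytically to $\rho = 0$, and its Taylor series there is
\begin{equation*}
\alpha = -\sum_{r=2}^{\infty}\frac{b_r\rho^{r-1}}{(r-1)!}.
\end{equation*}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main} Assuming Propositions \ref{avoid} and \ref{closedform}]
By \eqref{psiderivative} and Proposition \ref{closedform}, the main term in Proposition \ref{avoid} equals $\Psi_g(L) - L + O(L\rho^K)$, and $L\rho^K = O(\kappa)$. Hence the chains with $\gamma$ primitive and simple have $\mathbb{M}$-measure $e^{\Psi_g(L) - L}(1 + O(\kappa))$. By Lemma \ref{weight},
\begin{equation*}
\sum_{\gamma \text{ simple}}\omega_L(\ell_{\gamma}) = \frac{e^{\Psi_g(L)}}{2L}\big(1 + O(\kappa)\big),
\end{equation*}
where $\ell_{\gamma}$ is the length of $\gamma$.

Let $\Delta \in [g^{-1}, L_0/2]$. Integrate this identity over the interval $[L_0 - \Delta, L_0]$, first enlarged and then shrunk by $\delta^{1/2}$ at both ends. By \eqref{partition}, this bounds $N_X(L_0) - N_X(L_0 - \Delta)$ from above and from below, so that
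\begin{equation*}
N_X(L_0) - N_X(L_0 - \Delta) = \big(1 + O(\kappa)\big)\int_{L_0 - \Delta}^{L_0}\frac{e^{\Psi_g(L)}}{2L}\,dL.
\end{equation*}
The integrand has logarithmic derivative $\beta - L^{-1} = 1 + O(g^{-\varepsilon})$, which gives the theorem at $L_0$ for these $\Delta$. It extends to larger $\Delta$, since $N_X(L_0/2) \le g^{\eta}e^{L_0/2}$ is negligible. The case $\Delta = L_0$ gives \eqref{count}.
\end{proof}

\subsection{Proofs of Corollaries \ref{random} and \ref{arithmetic}}
\label{ProofCorollaries}

In both cases we must verify Definition \ref{regular}. Suppose that $\lambda_1(X)$ is bounded below by a constant and that the systole is at least $g^{-1}$. Then it suffices to check the third condition, with $g^{\eta/2}$ in place of $g^{\eta}$, for $R \le D\log g$, where $D$ is a large constant.

To see this, repeat Section \ref{Chains} with $n = 1$, $\delta = g^{-2}$ and $m \ge D\log g - 2$. Then \eqref{kernel} still holds, so $\mathbb{M}$ has mass at most $2$. Integrating Lemma \ref{weight} over $m \in [R-2,R+1]$ shows that $O(e^R)$ closed geodesics have length in $[R-1,R]$, for each $R \ge D\log g$.

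\begin{proof}[Proof of Corollary \ref{random}]
By \cite{Mir2}, with probability tending to $1$, the eigenvalue $\lambda_1(X)$ exceeds a positive constant and the systole exceeds $g^{-1}$. We also use the following consequence of the main geometric estimate of Lipnowski--Wright \cite{LW}. For any $D, \tau > 0$ and large $g$, there is a set $\mathcal{N} \subset \mathcal{M}_g$ of probability at least $1 - \tau$ such that
\begin{equation*}
\mathbb{E}\Big[\mathbf{1}_{\mathcal{N}}\sum_{\gamma}f(\ell_{\gamma})\Big] \le C\int_0^{\infty}f(\ell)\frac{\sinh^2(\ell/2)}{\ell}\,d\ell,
\end{equation*}
for each $f \ge 0$ supported in $[0, D\log g]$. Here the sum is over all closed geodesics. Take $f(\ell) = e^{-\ell}$ on this interval, so that the right side is $O(\log g)$. By Markov's inequality, $\sum_{\gamma} f(\ell_{\gamma}) \le g^{\eta/2}$ with probability at least $1 - \tau - o(1)$. Since $\tau$ is arbitrary, $X$ is $\eta$-regular with probability tending to $1$.
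\end{proof}

\begin{proof}[Proof of Corollary \ref{arithmetic}]
The genus of $X(p)$ and the index of $\Gamma(p)$ have order $p^3$, and the systole tends to $\infty$ \cite{BS}. Moreover, $\lambda_1 \ge \frac{3}{16}$ by \cite{Sel,JL}. For the third condition we count as in Sarnak--Xue \cite{SX}.

The subgroup $\Gamma(p)$ is normal in the cocompact group $\Gamma(1)$. So the number of closed geodesics of length at most $R$ is bounded by $O(p^3)$ times the number of nontrivial elements $x_0 + x_1\mathbf{i} + x_2\mathbf{j} + x_3\mathbf{ij} \equiv 1 \pmod p$ of norm one with all $|x_k| \le T$, where $T = Ce^{R/2}$. The norm equation is
\begin{equation*}
ax_1^2 + bx_2^2 = x_0^2 + abx_3^2 - 1.
\end{equation*}
It forces $x_0 \equiv 1 \pmod{p^2}$, and $x_0 \ne 1$ because the algebra has no zero divisors. Hence there are no solutions unless $T \ge p^2 - 1$. In that case there are $O(T/p^2)$ choices for $x_0$ and $O(T/p)$ for $x_3$. The divisor bound leaves $O_{\tau}(T^{\tau})$ choices for $(x_1,x_2)$, for any $\tau > 0$. The number of geodesics is therefore $O_{\tau}(e^{(1+\tau)R})$. For small $\tau$, this is at most $g^{\eta/2}e^R$ when $R \le D\log g$.
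\end{proof}

\section{The Probability of Avoiding Crossings}
\label{Avoiding}

Here we prove Proposition \ref{avoid}. After some elementary bounds, we write the probability as a polymer partition function and show that large polymers are negligible. We then evaluate the small polymers in the plane, and compare the result with an explicit product.

\subsection{Estimates for Single Crossings}

Consider $k \le K$ consecutive blocks, starting at $i$. By \eqref{kernel}, their law has density $1 + O(\delta)$ with respect to the law in which $v_i$ is uniform and the $h_j$ are independent with density $F$. Their path follows, within $O(\delta)$, the geodesic segment of length $km$ that is aimed from its starting point at its endpoint. We call this segment the \emph{straightening} of the blocks, and we divide it into $k$ \emph{pieces} of length $m$, labeled by the indices. Its initial vector is a rotation of $v_i$ by an angle that depends only on the $h_j$. So this vector has density $1 + O(\delta)$ on $Y$.

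We say that a subset of $\mathbb{H}$ \emph{overlaps} if it comes within distance $1$ of a nontrivial $\Gamma$-translate of itself.

\begin{lem}
\label{overlap}
Let $\Sigma \subset \mathbb{H}$ be a connected union of segments of total length at most $Km$. For uniformly random $v \in Y$ with lift $\widetilde{v} \in G$, the set $\widetilde{v}\Sigma$ overlaps with probability $O(g^{7\eta-1})$.
\end{lem}

\begin{proof}
Let $\gamma \in \Gamma$ be primitive of length $\ell$. A point at distance $d$ from its axis is moved by $\gamma^k$ a distance $R$, where $\sinh(R/2) = \cosh(d)\sinh(k\ell/2)$. So the points of $\langle\gamma\rangle\backslash\mathbb{H}$ moved at most $R$ have area at most $2\ell\sinh(R/2)/\sinh(k\ell/2)$. As $\ell \ge g^{-1}$, the sum of these areas over $k \ge 1$ is $O\big((\ell + \log g)e^{(R-\ell)/2}\big)$. Summing over $\ell \le R$ using regularity, we find for $R = O(m)$ that
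\begin{equation}
\label{loops}
\int_X \#\big\{\gamma \in \Gamma\setminus\{1\}: d(x,\gamma x) \le R\big\}\,dx = O(g^{\eta}me^R).
\end{equation}

Cover $\Sigma$ by $O(m)$ unit discs. If $\widetilde{v}\Sigma$ overlaps, then the images $x, y$ of two of their centers satisfy $d(\gamma x, y) \le 3$ for some $\gamma \ne 1$. Fix the two centers, and let $R$ be their distance. The point $x$ is uniform on $X$, and given $x$, the point $y$ is uniform on the circle of radius $R$ about it. Thus each $\gamma$ contributes probability $O(e^{-R})$, and only if $d(x,\gamma x) \le R + 3$. By \eqref{loops}, the total probability is $O(m^2 \cdot g^{\eta-1}m) = O(g^{7\eta-1})$.
\end{proof}

We record three bounds.
\begin{enumerate}
\item[(a)] If $e$ is an adjacent pair, then $\mathbb{P}[A_e] \le q$. This follows from Lemma \ref{overlap}.
\item[(b)] The segment $\sigma_i$ comes within distance $1$ of a given segment of length at most $m+1$ with probability $O(m^2/g) \le q$. Indeed, each point of its straightening is nearly uniform on $X$.
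\item[(c)] The positions of a piece in $\mathbb{H}$ for which it crosses a given piece have measure $m^2/(\pi^2\chi) \le q$ under $V^{-1}\mathrm{Haar}$. This follows from \eqref{crofton} and \eqref{haar}.
\end{enumerate}

\subsection{Bounds for Large Polymers}

The \emph{runs} of a set $S \subseteq \mathbb{Z}/n\mathbb{Z}$ are its maximal subsets of consecutive indices. For a set $E$ of pairs, let $\supp E$ be their union, and let $A_E = \bigcap_{e \in E}A_e$. Let $H(E)$ be the multigraph whose vertices are the runs of $\supp E$ and whose edges are the pairs in $E$. Distinct components of $H(E)$ involve independent blocks. So inclusion-exclusion gives
\begin{equation}
\label{inclusion}
\mathbb{P}[\text{no $A_e$ occurs}] = \mathcal{Z}(z), \qquad \text{where} \qquad z(S) = \sum_{\substack{\supp E = S \\ H(E) \text{ connected}}}(-1)^{|E|}\mathbb{P}[A_E].
\end{equation}

\begin{lem}
\label{large}
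For each index $i$ and each $s \ge 1$, we have $\sum_{S \ni i,\, |S| = s}|z(S)| \le (C\kappa^{1/17})^s$.
\end{lem}

\begin{proof}
Fix $S$ with $s$ elements and $r$ runs. Call a set $T$ of $r-1$ pairs in $S$ a \emph{tree} if it connects the runs. Let $\mathcal{C}$ be the event that each index of $S$ belongs to a pair $e \subseteq S$ for which $A_e$ occurs.

In any multigraph, the sum of $(-1)^{|E|}$ over connected spanning subgraphs $E$ is bounded in absolute value by the number of spanning trees \cite{Pen}. We apply this to the pairs that occur, after removing the condition $\supp E = S$ by inclusion-exclusion over the set of unused indices. This gives
\begin{equation}
\label{penrose}
|z(S)| \le 2^s\sum_T\mathbb{P}[A_T \cap \mathcal{C}].
\end{equation}
Distinct runs are independent. Removing leaves one at a time and using (b), we obtain $\mathbb{P}[A_T] \le q^{r-1}$.

We next gain from $\mathcal{C}$. Let $S'$ consist of the indices of $S$ at distance at least $3$ from $\supp T$, so that $|S'| \ge s - 10(r-1)$. On $\mathcal{C}$, choose for each $j \in S'$ a partner $j^* \in S$ such that $A_{\{j,j^*\}}$ occurs. Join distinct $j, k \in S'$ if they are within distance $3$, or if one is within distance $2$ of the partner of the other. This graph has at most $8|S'|$ edges. By Tur\'an's theorem, it has an independent set $J$ with $|J| \ge |S'|/17$. For $j \in J$, let $W_j = \{j-1,j,j+1\}$ if $j^*$ is adjacent to $j$, and let $W_j = \{j\}$ otherwise.

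There are at most $3^s$ possibilities for $J$ and the $W_j$. Fix one. The $W_j$ are at mutual distance at least $2$. Condition on the blocks at distance at least $2$ from all the $W_j$. These include the blocks of $\supp T$ and all the non-adjacent partners. The blocks of the different $W_j$ remain independent, with unchanged laws. By (a) and (b), each $j \in J$ has a partner of the prescribed kind with conditional probability at most $nq \le \kappa$. Therefore
\begin{equation}
\label{treecover}
\mathbb{P}[A_T\cap\mathcal{C}] \le 3^sq^{r-1}\kappa^{(s - 10(r-1))/17}.
\end{equation}

The number of sets $S \ni i$ with $s$ elements and $r$ runs is at most $s2^sn^{r-1}/(r-1)!$. For each one, Cayley's formula shows that the number of trees is $s^{r-2}$ times the product of the sizes of the runs, which is at most $2^ss^{r-1}$. We combine these counts with \eqref{penrose} and \eqref{treecover}, use $s^{r-1}/(r-1)! \le e^s$ and $(nq)^{r-1} \le \kappa^{r-1}$, and sum over $r \le s$.
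\end{proof}

\subsection{Evaluation of Small Polymers}

Let $E$ be a set of pairs such that $H(E)$ is connected and has $r$ vertices. For each run of $\supp E$, take a geodesic segment made of consecutive pieces of length $m$, labeled by the indices of the run. Fix the first segment in $\mathbb{H}$, and position each of the others according to $V^{-1}\mathrm{Haar}$. Let $p(E)$ be the measure of the positions in which the pieces $i$ and $j$ cross, for each $\{i,j\} \in E$.

By (c), we have $p(E) \le q^{r-1}$. Two lines cross at most once, so $p(E) = 0$ unless $H(E)$ is a simple graph. The number $p(E)$ depends on $X$ only through its genus.

\begin{lem}
\label{small}
If $|\supp E| \le K$, then $\mathbb{P}[A_E] = p(E) + O(q^r)$.
\end{lem}

\begin{proof}
Replace each run by its straightening. Up to an error $O(\delta)$, these are independent segments with uniform initial vectors.

Let $e$ join two different runs. Then $A_e$ occurs if and only if the two corresponding pieces cross, apart from two exceptional cases. In the first, an endpoint of one piece is within $O(\delta^{1/3})$ of the other piece. In the second, the pieces have tangent vectors within $O(\delta^{1/3})$ of each other, up to sign. These cases have probability $O(m^2\delta^{1/3}) = O(q^r)$, and we discard them.

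Fix a spanning tree $T \subseteq E$ of $H(E)$. By a \emph{lift} we mean a choice of lifts of the $r$ segments to $\mathbb{H}$, modulo the diagonal action of $\Gamma$, in which all pairs in $T$ cross. If $A_E$ occurs, then a lift exists. By unfolding, the expected number of lifts with a given property is computed by integrating the first segment against $dv$ and the relative positions of the others against $V^{-1}\mathrm{Haar}$. So the expected number of lifts in which all pairs in $E$ cross is $p(E)$. By (c) and Lemma \ref{overlap}, the expected number of overlapping lifts is at most $q^r$.

Finally, suppose that some lift does not overlap. Then it is the only lift, no $A_e$ occurs within a single run, and two pieces cross in $X$ exactly when they cross in this lift. Hence $A_E$ occurs exactly when all pairs in $E$ cross in the lift. This proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{avoid}}

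Call a set $B$ of pairs an \emph{atom} if $H(B)$ is an irreducible graph with $r_B \le K$ vertices and each run of $\supp B$ has at most two elements. Its weight is $w(B) = (-1)^{|B|}p(B)$. There are $O(n^{r-1})$ atoms with $r_B = r$ whose support contains a given index, and $|w(B)| \le q^{r_B-1}$.

\begin{lem}
\label{product}
We have $\log\mathcal{Z}(z) = \sum_Bw(B) + O(\kappa)$, where the sum is over all atoms.
\end{lem}

\begin{proof}
Say that two atoms touch if their supports are within distance $1$. Let $z'(S)$ be the sum of $\prod_{B\in\mathcal{B}}w(B)$ over all sets $\mathcal{B}$ of atoms that are connected under touching and have total support $S$. Then $\mathcal{Z}(z') = \prod_B(1 + w(B))$. Since $\sum_Bw(B)^2 = O(n^2q^2)$, it suffices to show that $\log\mathcal{Z}(z) - \log\mathcal{Z}(z') = O(\kappa)$.

We first bound $z'$. Set $t(B) = |w(B)|\kappa^{-|\supp B|/17}$. As $|\supp B| \le 4(r_B-1)$, we have for each $i$ that
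\begin{equation*}
\sum_{B:\, i\in\supp B}t(B)e^{|\supp B|} = O(\kappa^{13/17}) \le \frac13.
\end{equation*}
Consider the connected sets containing a given atom $B$, each weighted by the product of $t$ over its other members. An atom touching $B$ contains one of at most $3|\supp B|$ indices. So, by induction on the depth of a spanning tree, the total weight of these sets is at most $e^{|\supp B|}$. It follows that
\begin{equation*}
\sum_{S\ni i}|z'(S)|\kappa^{-|S|/17} \le \frac13.
\end{equation*}
By this bound and Lemma \ref{large}, Lemma \ref{polymer} applies to $z$ and $z'$. The sets with $|S| > K$ contribute $O(n\kappa^{K/17}) = O(\kappa)$ to the sum there.

Now let $|S| \le K$, and suppose $S$ has $r$ runs. We claim that $z(S) - z'(S) = O(q^r)$. There are $O(n^r)$ such sets and $nq \le \kappa$, so the claim implies the lemma.

To a set $\mathcal{B}$ contributing to $z'(S)$, associate the bipartite multigraph between its atoms and the runs of $S$, with one edge for each run of each atom. This graph is connected. Hence $\sum_{B\in\mathcal{B}}(r_B-1) \ge r-1$, with equality exactly when the graph is a tree. The sets $\mathcal{B}$ for which it is not a tree contribute $O(q^r)$. Taking the union of the atoms identifies the remaining $\mathcal{B}$ with certain sets $E$ in \eqref{inclusion}. These are the $E$ for which $H(E)$ is simple and each maximal irreducible subgraph of $H(E)$ is given by an atom.

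On the other hand, Lemma \ref{small} allows us to replace $\mathbb{P}[A_E]$ by $p(E)$ in $z(S)$, and so to assume that $H(E)$ is simple. By the invariance of Haar measure, $p(E)$ is then a product of factors indexed by the maximal irreducible subgraphs of $H(E)$. If such a subgraph is given by an atom $B$, its factor is $p(B)$. Otherwise it uses two non-adjacent pieces of one run, so two of its crossings are at least $m$ apart. By Lemma \ref{tail}, its factor is then $O(m^Ke^{-m/2}) = O(q^r)$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{avoid}]
By \eqref{inclusion} and Lemma \ref{product}, it remains to sum the weights of the atoms. Fix an irreducible graph $H$ on $\{1,\ldots,r\}$, with $r \le K$. Consider families $(x_1,\ldots,x_r)$ realizing $H$ in which each line is oriented and has an arclength coordinate with values in $\mathbb{R}/L\mathbb{Z}$. Fix $x_1$ with its coordinate, and identify families that differ by a translation of length $L$ along $x_1$. Give each of the other lines the measure \eqref{haar}. Its orientation and coordinate have total mass $2L/(2\pi^2\chi) = \rho$. So these families have total measure $L\rho^{r-1}b(H)$.

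The coordinates cut the lines into pieces labeled by $\mathbb{Z}/n\mathbb{Z}$, so each crossing determines a pair of indices. Consider the sum of $p(B)$ over atoms $B$ equipped with an identification of $H(B)$ with $H$. It equals the measure of the families for which these pairs form an atom, with each line contributing one run through one or two consecutive pieces.

A family has this property if its crossings have diameter less than $m$ and their coordinates on different lines differ by more than $3m$. By Lemma \ref{tail}, the remaining families have measure $L\rho^{r-1}O(e^{-m/2} + m/L) = O(\kappa)$. Summing over $H$ with signs, and dividing by the $r!$ labelings of the runs, we obtain
\begin{equation*}
\sum_{B:\, r_B = r}w(B) = \frac{Lb_r\rho^{r-1}}{r!} + O(\kappa).
\end{equation*}
Summing over $r \in [2,K]$ gives the proposition.
\end{proof}

\section{Summation of the Virial Series}
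\label{Summation}

It remains to prove Proposition \ref{closedform}. In this section $\rho$ is a formal variable. Integrals, limits and error terms for power series in $\rho$ are understood one coefficient at a time.

\subsection{The Gas of Non-Crossing Lines}

Let $\mathcal{L}_R$ be the set of lines that meet the disc $D_R$ of radius $R$ about a fixed origin; it has finite measure. Given an activity $\zeta: \mathcal{L}_R \rightarrow \rho\mathbb{R}[[\rho]]$ and a set $\mathcal{U}$ of lines, define
\begin{equation*}
Z(\mathcal{U}) = \sum_{k=0}^{\infty}\frac{1}{k!}\int_{(\mathcal{U}\cap\mathcal{L}_R)^k}\mathbf{1}_{\{\text{no two $x_j$ cross}\}}\prod_{j=1}^k\zeta(x_j)\,d\mu(x_j),
\end{equation*}
and let $Z = Z(\mathcal{L}_R)$. For disjoint lines $x, y \in \mathcal{L}_R$, set
\begin{equation*}
P_R(x) = \frac{Z(\text{lines not crossing $x$})}{Z}; \qquad Q_R(x,y) = \frac{Z(\text{lines crossing neither $x$ nor $y$})}{Z\,P_R(x)P_R(y)}.
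\end{equation*}
Thus $\zeta P_R$ is the density of the gas, and $Q_R$ is its normalized pair correlation. The following classical identities hold for any hard-core gas on a finite measure space; see \cite{Ste}, and \cite{JKT} for a recent account of the inversion.

\begin{lem}[Mayer's density expansions]
\label{mayer}
There is a unique activity, with bounded measurable coefficients, for which $\zeta(x)P_R(x) = \rho$ on $\mathcal{L}_R$. For this activity,
\begin{align*}
\log P_R(x) &= \sum_{r=2}^{\infty}\frac{\rho^{r-1}}{(r-1)!}\sum_H(-1)^{|H|}\mu^{r-1}\big\{\mathbf{x}\in\mathcal{L}_R^{r-1}: (x,\mathbf{x}) \text{ \emph{realizes} } H\big\}; \\
Q_R(x,y) &= 1 + \sum_{k=1}^{\infty}\frac{\rho^k}{k!}\sum_J(-1)^{|J|}\mu^k\big\{\mathbf{x}\in\mathcal{L}_R^k: (x,y,\mathbf{x}) \text{ \emph{realizes} } J\big\}.
\end{align*}
Here $H$ ranges over the irreducible graphs on $\{1,\ldots,r\}$. The graph $J$ ranges over those on $\{1,\ldots,k+2\}$ that do not contain the edge $\{1,2\}$ and are irreducible once it is added.
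\end{lem}

We use this activity from now on. For ideal points $a$ and $b$, let $Z[a,b]$ be the partition function of the lines with both endpoints in the counterclockwise arc from $a$ to $b$. If $x = ab$ is the line joining these points, then $P_R(x) = Z[a,b]Z[b,a]/Z$.

Let $a, c, d, b$ be ideal points in counterclockwise order, and let $x = ab$ and $y = cd$. Define
\begin{equation}
\label{visible}
U_R(x,y) = \frac{Z[a,c]\,Z[d,b]\,Z}{Z[a,b]\,Z[d,c]}; \qquad \xi(x,y) = \frac{|a-b||c-d|}{|a-c||d-b|}.
\end{equation}
The series $U_R$ is the part of $Q_R$ coming from configurations in which no line separates $x$ from $y$. For two functions of pairs of disjoint lines, let $(f_1*f_2)(x,y)$ denote the integral of $f_1(x,x')f_2(x',y)\,d\mu(x')$ over the lines $x'$ that separate $x$ from $y$. Such lines belong to $\mathcal{L}_R$ if $x$ and $y$ do.

\begin{lem}
\label{identities}
We have $Q_R = U_R + \rho\,U_R*Q_R$. Moreover, if $ab$, $cd$, $ac$ and $db$ all lie in $\mathcal{L}_R$, then
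\begin{equation}
\label{flip}
\frac{U_R(ab,cd)}{U_R(ac,db)} = \frac{P_R(ac)P_R(db)}{P_R(ab)P_R(cd)}.
\end{equation}
\end{lem}

\begin{proof}
Let $W(x,y)$ be the partition function of the lines lying between $x$ and $y$. Then
\begin{equation*}
Q_R(x,y) = \frac{W(x,y)Z}{Z[a,b]Z[d,c]}.
\end{equation*}
Decompose a configuration according to the separating line $x' = a'b'$ closest to $x$, if there is one. This gives
\begin{equation*}
W(x,y) = Z[a,c]Z[d,b] + \int\zeta(x')Z[a,a']Z[b',b]W(x',y)\,d\mu(x').
\end{equation*}
Since $\zeta(x') = \rho Z/(Z[a',b']Z[b',a'])$, this is the first identity. The second follows from \eqref{visible}, which gives $U_R(ac,db) = Z[c,d]Z[b,a]Z/(Z[c,a]Z[b,d])$.
\end{proof}

\subsection{The Infinite Volume Limit}

We begin with $P_R$. Recall the series $\alpha$ from Proposition \ref{closedform}.

\begin{lem}
\label{limitp}
For each line $x$, the series $\log P_R(x) + \alpha\cdot\mathrm{length}(x\cap D_R)$ converges as $R$ tends to $\infty$. Its limit does not depend on $x$.
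\end{lem}

\begin{proof}
Fix a graph $H$ in Lemma \ref{mayer} and a neighbor $k$ of $1$. Disintegrate the corresponding measure over the position $s$ of $x\cap x_k$, writing it as $\int_x\nu_R(s)\,ds$ with $0 \le \nu_R \le b(H)$. Let $t$ be the distance from $s$ to the nearer endpoint of $x\cap D_R$.

If $s \in D_R$, then $D_R$ contains the disc of radius $t - O(1)$ about $s$. So Lemma \ref{tail} gives $b(H) - \nu_R(s) = O(e^{-t/2})$. If $s \notin D_R$, then $D_R$ is seen from $s$ under an angle $O(e^{-t})$, which restricts the direction of $x_k$. Separating the families of diameter at most $t$ from the others, we obtain $\nu_R(s) = O\big((1+t)^re^{-t} + e^{-t/2}\big)$.

Viewed from an endpoint of $x\cap D_R$, the disc $D_R$ converges to a horodisc whose boundary is orthogonal to $x$. Hence, for fixed $t$ on a given side of the endpoint, $\nu_R(s)$ has a limit that does not depend on $x$. By dominated convergence, the same holds for $\int_x\nu_R - b(H)\,\mathrm{length}(x\cap D_R)$.
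\end{proof}

To treat $Q_R$ and $U_R$, we work in the half-plane model. Let $x_0$ be the line with endpoints $0$ and $1$. For a line $y = cd$ with $0 < c < d < 1$, write $|y| = d - c$. For an isometry invariant function $f$ of pairs of disjoint lines, and for $s \ge 0$, set
\begin{equation*}
\widehat{f}(s) = \int_{0<c<d<1}f(x_0,y)|y|^{1+s}\,d\mu(y).
\end{equation*}
Invariance under affine maps shows that the transform of $f_1*f_2$ is $\widehat{f}_1\widehat{f}_2$. The constant function $1$ has transform $1/(s(s+1))$.

\begin{lem}
\label{limitq}
For almost every pair of disjoint lines, $Q_R$ and $U_R$ converge to isometry invariant series $Q$ and $U$. Their transforms exist for $s > 0$, and
\begin{equation}
\label{renewal}
\widehat{U}(s)^{-1} = \rho + s + O(s^2), \qquad \text{as $s$ tends to $0$}.
\end{equation}
\end{lem}

\begin{proof}
For a graph $J$ in Lemma \ref{mayer}, let $I_J(x,y)$ be the measure of all $\mathbf{x}$ such that $(x,y,\mathbf{x})$ realizes $J$. We claim that $\widehat{I}_J(0) < \infty$.

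The number $|y|$ is the probability that the vertical line through a uniform point $u \in (0,1)$ crosses $y$. This vertical line meets $x_0$ at an angle $\theta$ with $u = (1 \pm \cos\theta)/2$. So $\theta$ has the law $\frac12\sin\theta\,d\theta$ that appears in \eqref{crofton}. By invariance under translations along $x_0$, it follows that $\widehat{I}_J(0) \le b(J')$, where $J'$ is obtained from $J$ by adding a new vertex joined to $1$ and $2$. The graph $J'$ is irreducible, so the claim follows from Lemma \ref{tail}.

Hence $I_J$ is finite almost everywhere, $Q_R$ converges to an invariant series $Q$, and $\widehat{Q}(s) = s^{-1} + O(1)$. The identity $U_R = Q_R - \rho\,U_R*Q_R$ determines the coefficients of $U_R$ recursively. It bounds each of them, uniformly in $R$, by a finite sum of convolutions of the functions $1$ and $I_J$. These convolutions have finite transforms for $s > 0$. By dominated convergence, $U_R$ converges almost everywhere to an invariant series $U$ with $\widehat{Q} = \widehat{U} + \rho\widehat{U}\widehat{Q}$. Thus $\widehat{U}^{-1} = \rho + \widehat{Q}^{-1}$, which gives \eqref{renewal}.
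\end{proof}

The next lemma identifies $U$ up to a constant.

\begin{lem}
\label{power}
There is a series $c_0 \in 1 + \rho\mathbb{R}[[\rho]]$ such that $U = c_0\,\xi^{\alpha}$ almost everywhere.
\end{lem}

\begin{proof}
The cross-ratio $\xi$ determines a pair of disjoint lines up to isometry. So $\log U = f(\log\xi)$, where $f$ has measurable coefficients.

No factor in the formula \eqref{visible} for $U_R$ involves both $a$ and $d$. Therefore the mixed second difference of $\log U_R$ in $a$ and $d$ vanishes, and the same holds almost everywhere for $\log U$. For fixed $b$ and $c$, we have $\log\xi = t_1 + t_2$, where $t_1$ depends only on $a$, $t_2$ depends only on $d$, and each ranges over $\mathbb{R}$. Hence $f(t_1+t_2)$ is almost everywhere the sum of a function of $t_1$ and a function of $t_2$. Being measurable, $f$ is affine almost everywhere. Thus $U = c_0\,\xi^{\alpha'}$ for some series $\alpha'$.

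To find $\alpha'$, take logarithms in \eqref{flip} and let $R$ tend to $\infty$. Since $\xi(ac,db) = \xi(ab,cd)^{-1}$, the left side tends to $2\alpha'\log\xi(ab,cd)$. In the disc model centered at the origin,
\begin{equation*}
\mathrm{length}(ab\cap D_R) = 2R + 2\log\big(|a-b|/2\big) + o(1).
\end{equation*}
So, by Lemma \ref{limitp}, the right side tends to $2\alpha\log\xi(ab,cd)$. Hence $\alpha' = \alpha$.
\end{proof}

\subsection{Proof of Proposition \ref{closedform}}

We now compare the two descriptions of $U$.

\begin{proof}[Proof of Proposition \ref{closedform}]
By Lemma \ref{power} and Dirichlet's integral, we have for $s > 0$ that
\begin{equation*}
\widehat{U}(s) = c_0\int_{0<c<d<1}c^{-\alpha}(d-c)^{\alpha+s-1}(1-d)^{-\alpha}\,dc\,dd = c_0\frac{\Gamma(1-\alpha)^2\,\Gamma(\alpha+s)}{\Gamma(2-\alpha+s)}.
\end{equation*}
The substitution of the formal series $\alpha$ is valid because $\alpha$ has no constant term and the integral is analytic near $\alpha = 0$.

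The function $h(t,s) = \Gamma(2-t+s)/\Gamma(t+s)$ is analytic near $(0,0)$. By \eqref{renewal},
\begin{equation*}
h(\alpha,s) = c_0\,\Gamma(1-\alpha)^2\big(\rho + s + O(s^2)\big),
\end{equation*}
and hence $h(\alpha,0) = \rho\,\partial_sh(\alpha,0)$. By the reflection formula for the Gamma function,
\begin{equation*}
\frac{\partial_sh(t,0)}{h(t,0)} = \frac{\Gamma'(2-t)}{\Gamma(2-t)} - \frac{\Gamma'(t)}{\Gamma(t)} = \frac{1}{1-t} + \pi\cot(\pi t).
\end{equation*}
The reciprocal $\phi(t)$ of this expression is analytic at $0$, with $\phi(t) = t + O(t^2)$, and we have shown that $\phi(\alpha) = \rho$. So $\alpha$ is the Taylor series of the local inverse of $\phi$. By Definition \ref{psi}, this inverse is $1 - \beta(\rho)$.
\end{proof}

\begin{rem}
Proposition \ref{closedform} gives $\alpha = \rho + \rho^2 + (2 - \frac{\pi^2}{3})\rho^3 + \cdots$, which can be checked by direct integration. An edge has $b(H) = 1$ and a triangle has $b(H) = 2$. A $4$-cycle with zero, one and two diagonals has $b(H) = 8 + \frac{\pi^2}{3}$, $8 - \frac{\pi^2}{3}$ and $12 - \pi^2$, respectively. Thus $b_2 = -1$, $b_3 = -2$ and $b_4 = 2\pi^2 - 12$, as required.
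\end{rem}

\begin{thebibliography}{99}

\bibitem{Agg} A. Aggarwal, Large Genus Asymptotics for Intersection Numbers and Principal Strata Volumes of Quadratic Differentials, \emph{Invent. Math.} \textbf{226}, 2021.

\bibitem{BS} P. Buser and P. Sarnak, On the Period Matrix of a Riemann Surface of Large Genus, \emph{Invent. Math.} \textbf{117}, 1994.

\bibitem{CHH} M. Cowling, U. Haagerup, and R. Howe, Almost $L^2$ Matrix Coefficients, \emph{J. Reine Angew. Math.} \textbf{387}, 1988.

\bibitem{CW} N. Curien and W. Werner, The Markovian Hyperbolic Triangulation, \emph{J. Eur. Math. Soc.} \textbf{15}, 2013.

\bibitem{DGZZ} V. Delecroix, \'E. Goujard, P. Zograf, and A. Zorich, Large Genus Asymptotic Geometry of Random Square-Tiled Surfaces and of Random Multicurves, \emph{Invent. Math.} \textbf{230}, 2022.

\bibitem{Dob} R. L. Dobrushin, Estimates of Semi-invariants for the Ising Model at Low Temperatures, \emph{Amer. Math. Soc. Transl. Ser. 2} \textbf{177}, 1996.

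\bibitem{DS} B. Dozier and J. Sapir, Counting Geodesics on Expander Surfaces, arXiv:2304.07938.

\bibitem{EMM} A. Eskin, M. Mirzakhani, and A. Mohammadi, Effective Counting of Simple Closed Geodesics on Hyperbolic Surfaces, \emph{J. Eur. Math. Soc.} \textbf{24}, 2022.

\bibitem{Hub} H. Huber, Zur analytischen Theorie hyperbolischer Raumformen und Bewegungsgruppen, \emph{Math. Ann.} \textbf{138}, 1959.

\bibitem{JL} H. Jacquet and R. P. Langlands, \emph{Automorphic Forms on $\mathrm{GL}(2)$}, Lecture Notes in Math. \textbf{114}, Springer, 1970.

\bibitem{JKT} S. Jansen, T. Kuna, and D. Tsagkarogiannis, Virial Inversion and Density Functionals, \emph{J. Funct. Anal.} \textbf{284}, 2023.

\bibitem{LW} M. Lipnowski and A. Wright, Towards Optimal Spectral Gaps in Large Genus, \emph{Ann. Probab.} \textbf{52}, 2024.

\bibitem{LX} K. Liu and H. Xu, Uniform Asymptotics and the Weil--Petersson Constant, arXiv:2610.33752.

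\bibitem{Mar} G. A. Margulis, \emph{On Some Aspects of the Theory of Anosov Systems}, Springer, 2004.

\bibitem{Mir1} M. Mirzakhani, Growth of the Number of Simple Closed Geodesics on Hyperbolic Surfaces, \emph{Ann. Math.} \textbf{168}, 2008.

\bibitem{Mir2} M. Mirzakhani, Growth of Weil--Petersson Volumes and Random Hyperbolic Surfaces of Large Genus, \emph{J. Differential Geom.} \textbf{94}, 2013.

\bibitem{MP} M. Mirzakhani and B. Petri, Lengths of Closed Geodesics on Random Surfaces of Large Genus, \emph{Comment. Math. Helv.} \textbf{94}, 2019.

\bibitem{MZ} M. Mirzakhani and P. Zograf, Towards Large Genus Asymptotics of Intersection Numbers on Moduli Spaces of Curves, \emph{Geom. Funct. Anal.} \textbf{25}, 2015.

\bibitem{Pen} O. Penrose, Convergence of Fugacity Expansions for Classical Systems, In: \emph{Statistical Mechanics: Foundations and Applications}, Benjamin, 1967.

\bibitem{PT} E. Pulvirenti and D. Tsagkarogiannis, Cluster Expansion in the Canonical Ensemble, \emph{Commun. Math. Phys.} \textbf{316}, 2012.

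\bibitem{SSS} P. Saad, S. H. Shenker, and D. Stanford, JT Gravity as a Matrix Integral, arXiv:1903.11115.

\bibitem{SX} P. Sarnak and X. Xue, Bounds for Multiplicities of Automorphic Representations, \emph{Duke Math. J.} \textbf{64}, 1991.

\bibitem{Sel} A. Selberg, On the Estimation of Fourier Coefficients of Modular Forms, \emph{Proc. Sympos. Pure Math.} \textbf{8}, 1965.

\bibitem{Ste} G. Stell, Cluster Expansions for Classical Systems in Equilibrium, In: \emph{The Equilibrium Theory of Classical Fluids}, Benjamin, 1964.

\bibitem{WLQ} Q. Wang, Z. Li, B. Qiu, S. Wang, Y. Zhong, K. Chen, and R. Xia, Uniform Large-Genus Asymptotics of Weil--Petersson Volumes and Phase Transitions of Random Hyperbolic Surfaces, arXiv:2610.35492.

\bibitem{WX} Y. Wu and Y. Xue, Prime Geodesic Theorem and Closed Geodesics for Large Genus, arXiv:2209.10415.

\end{thebibliography}

\end{document}
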